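\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sU}{\mathscr U}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
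\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Rigidity for ultrapowers of von Neumann algebras of graph product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Chifan, Davis and Drimbe showed that certain graph product groups can be recognized from their von Neumann algebras. We show that the underlying graph can often be recognized from much less, namely from a tracial ultrapower of the algebra. For a class containing almost all finite graphs, two graph products of non-trivial amenable groups have elementarily equivalent II$_1$ factors only if their graphs are isomorphic. In particular, the right-angled Artin and Coxeter groups over these graphs are classified by the first-order theories of their factors. The graph is also recovered for graph products of non-abelian free groups over rigid graphs, a class which includes the flower-shaped graphs.
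\end{abstract}

\section{Introduction}

A basic problem about the von Neumann algebra $\L(\Ga)$ of a countable group $\Ga$ is to decide which features of $\Ga$ it retains. By Connes' theorem \cite{Co76}, all icc amenable groups give the same factor. For non-amenable groups, Popa's deformation/rigidity theory has shown that product and amalgam decompositions are often retained; see for instance \cite{Po03,IPP05,Po06,CH08}.

Graph products \cite{Gr90} combine these two kinds of decomposition. Chifan, Davis and Drimbe \cite{CDD22,CDD23} studied graph products of property (T) wreath-like product groups over cycles of cliques. When the cliques have distinct sizes, they recognized these groups from their factors among all non-trivial graph products of infinite groups. The graph has since been recovered from the isomorphism class of the algebra in much greater generality, by Borst, Caspers and Chen \cite{BCC24}, Drimbe and Vaes \cite{DV25}, and Horbez and Ioana \cite{HI25}. The last paper classifies the factors of right-angled Artin groups over transvection-free graphs. It leaves open the case of finite-dimensional vertex algebras, which includes right-angled Coxeter groups.

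Two II$_1$ factors are \emph{elementarily equivalent}, written $\M\equiv\N$, if $\M^\omega\cong\N^{\omega'}$ for some ultrafilters $\omega,\omega'$. Equivalently, they have the same continuous first-order theory. This relation is far coarser than isomorphism: each of its classes contains a continuum of non-isomorphic separable factors \cite{FHS11}. It has also proved hard to tell its classes apart. Infinitely many classes were first found, among McDuff factors, in \cite{BCI15}. The first two inequivalent factors without property Gamma appeared in \cite{CIKE22}. More recently, Peterson \cite{Pe26} brought deformation/rigidity methods to ultraproducts. He separated $\L(\mathbb F_2)$ from $\L({\rm SL}_3(\mathbb Z))$ and obtained a Bass--Serre type rigidity theorem there.

In this paper we show that graph products are rigid even for this coarse relation. To our knowledge, these are the first results in which the graph of a general right-angled Artin or Coxeter group is recovered from an ultrapower of its factor.

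\subsection{Statements of the main results}

All graphs are finite, non-empty and simple. Given a graph $\sG$ with vertex set $V$ and countable groups $\{\Ga_v\}_{v\in V}$, the \emph{graph product} $\sG\{\Ga_v\}$ is obtained from $\ast_{v}\Ga_v$ by making the groups at adjacent vertices commute. It is a right-angled Artin group if every $\Ga_v$ is $\mathbb Z$, and a right-angled Coxeter group if every $\Ga_v$ is $\mathbb Z/2\mathbb Z$.

\begin{defn}\label{def.ext}
A graph has the \emph{extension property} if, for all disjoint sets of vertices $U,U'$ with $|U|+|U'|\leq 17$, some vertex outside $U\cup U'$ is adjacent to every vertex of $U$ and to no vertex of $U'$.
\end{defn}

\begin{ex}
Almost all graphs have the extension property. Indeed, a uniformly random graph on $k$ vertices fails it with probability $O(k^{17}(1-2^{-17})^{k})$. All sufficiently large Paley graphs have it \cite{BEH81}.
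\end{ex}

\begin{main}\label{A}
Let $\sG,\sH$ be graphs with the extension property. Let $\Ga=\sG\{\Ga_v\}$ and $\La=\sH\{\La_w\}$ be graph products of arbitrary non-trivial countable amenable groups, finite or infinite.

\noindent If $\L(\Ga)\equiv\L(\La)$, then $\sG\cong\sH$.
\end{main}

The vertex groups cannot be recovered in general, since $\L(\mathbb Z)\cong\L(\mathbb Z^2)$. For the two classical families we obtain a complete classification.

\begin{mcor}\label{B}
Let each of $\Ga,\La$ be a right-angled Artin or Coxeter group over a graph with the extension property. Then
\[
\L(\Ga)\equiv\L(\La)\iff \L(\Ga)\cong\L(\La)\iff \Ga\cong\La .
\]
\end{mcor}

For free vertex groups a much weaker condition on the graph suffices. Following \cite{BCC24}, a graph is \emph{rigid} if $\lk(\lk(v))=\{v\}$ for every vertex $v$. Here $\lk(S)$ is the set of vertices adjacent to all vertices of $S$. Complete graphs, cycles of length at least $5$ and the flower-shaped graphs of \cite{CDD22,CDD23} are rigid.

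\begin{main}\label{C}
Let $\sG,\sH$ be rigid graphs and let $\Ga=\sG\{\Ga_v\}$, $\La=\sH\{\La_w\}$. Assume that every vertex group is non-amenable and is a free product of finitely many countable amenable groups, for example $\mathbb F_k$ with $2\leq k<\infty$.

\noindent If $\L(\Ga)\equiv\L(\La)$, then $\sG\cong\sH$.
\end{main}

Thus graph products of copies of $\mathbb F_2$ over rigid graphs are also classified by the theories of their factors. Like the main theorem of \cite{CDD23}, these are recognition results within a class of graph products. We make no claim about an arbitrary group $\La$ with $\L(\La)\equiv\L(\Ga)$, and we do not treat property (T) vertex groups.

There are two obstacles to using the known arguments in an ultrapower. The first is that a deformation $(\alpha_t)$ of $\M$ is not continuous on $\M^\omega$. We let $t$ vary with the index of the ultrapower, and take the largest dyadic scale at which a given finite set is still approximately conjugate to its deformation. Popa's spectral gap and doubling arguments \cite{Po03,Po06}, applied to the deformation of \cite{IPP05}, turn approximate conjugacy at one scale into exact conjugacy at the next. So the largest scale cannot be small. This gives an ultrapower counterpart (Theorem \ref{dichotomy}) of the results on commuting subalgebras in \cite{CH08,CdSS17}.

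The second obstacle is that ultrapowers contain commuting subalgebras unrelated to the graph. Writing $\M=\mathbb M_K(\mathbb C)\otimes\M^{1/K}$ and letting $K\to\infty$ produces commuting non-amenable subfactors with trivial joint commutant, even in $\L(\mathbb F_2)^\omega$. We use a notion of relative amenability for which ultraproducts of matrix algebras count as amenable. This notion refers to the presentation of $\M^\omega$ as an ultrapower, so an abstract isomorphism need not obviously respect it. An idea from Haagerup's proof of Connes' theorem \cite{Ha85} lets us witness it by a single element of $\M^\omega$ (Proposition \ref{matrixmodel}). That element can be transported by any isomorphism.

\section{Preliminaries}

\subsection{Terminology}

Ultrafilters are countably incomplete and live on arbitrary sets, whose elements we denote by $n$. This is no loss in the definition of $\equiv$, because one can take a further ultrapower of both sides. It allows the usual diagonal arguments. We represent $x\in\M^\omega$ by a family $(x_n)$ with $\|x_n\|\leq\|x\|$, and unitaries by families of unitaries. ``Almost all $n$'' refers to $\omega$.

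The letters $\P,\Q$, possibly with indices, denote unital \emph{separable} von Neumann subalgebras of an ultrapower. We call $(\P,\Q)$ an \emph{irreducible pair} in $\M^\omega$ if $\P$ and $\Q$ commute and $(\P\vee\Q)'\cap\M^\omega=\mathbb C1$.

Since $\mathbb F_2=\langle a_1,a_2\rangle$ is non-amenable, there is $\kappa>0$ such that
\begin{equation}\label{gap}
\|\xi\|\leq\kappa\max_{i}\|\pi(a_i)\xi-\xi\|
\end{equation}
for every vector $\xi$ in every unitary representation $\pi$ weakly contained in the regular one. This applies to permutation representations with amenable stabilizers.

\subsection{Graph product groups}

From now on $\Ga=\sG\{\Ga_v\}$ is a graph product of non-trivial countable amenable groups, with vertex set $V$, and $\M=\L(\Ga)$. For $S\subset V$ put $\Ga_S=\langle\Ga_v:v\in S\rangle$ and $\M_S=\L(\Ga_S)$. We set $\lk\emptyset=V$ and $\st w=\{w\}\cup\lk w$. Sets $S,T$ are \emph{joined} if $T\subset\lk S$; they are then disjoint. For each vertex $w$ we have \cite{Gr90}
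\begin{equation}\label{amalgam}
\Ga=\Ga_{V\setminus\{w\}}\ast_{\Ga_{\lk w}}\Ga_{\st w}.
\end{equation}

\begin{prop}[{\cite[Proposition 3.4, Lemma 3.9, Proposition 3.13]{AM10}}]\label{AM}
Let $S,T\subset V$ and $g\in\Ga$.
\begin{enumerate}
\item $\Ga_S\cap g\Ga_Tg^{-1}=h\Ga_Uh^{-1}$ for some $h\in\Ga_S$ and $U\subset S\cap T$.
\item If $g\Ga_Sg^{-1}\subset\Ga_S$, then $g\in\Ga_{S\cup\lk S}$.
\end{enumerate}
\end{prop}

The \emph{components} of $S\subset V$ are its connected components in the complement graph of $\sG$. They are pairwise joined, so $\Ga_S$ is the direct product of their groups. We call $S$ \emph{indecomposable} if it has exactly one component, \emph{large} if $\Ga_S$ is non-amenable, and \emph{essential} if all its components are large. Any union of large indecomposable sets is essential, including the empty union.

\begin{lem}\label{commutant}
\begin{enumerate}
\item If $A$ is large and indecomposable, then $\Ga_A$ contains a malnormal copy of $\mathbb F_2$.
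\item If $S$ is essential, then $\M_S'\cap\M^\omega=\M_{\lk S}^\omega$. In particular, $\M_S'\cap\M=\M_{\lk S}$ and $\M_S$ is a factor.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be large and indecomposable, so that $|A|\geq2$. For $w\in A$ consider the splitting \eqref{amalgam} of $\Ga_A$. The edge group is proper in both factors. It has index $2$ in both only if $\Ga_A$ is infinite dihedral, which is excluded. So the action on the Bass--Serre tree is minimal, and by ping-pong some copy $F_w$ of $\mathbb F_2$ in $\Ga_A$ acts freely on this tree.

1. A finite normal subgroup of $\Ga_A$ acts trivially on each of these trees. It therefore lies in $\bigcap_{w\in A}\Ga_{A\cap\lk w}=1$. By \cite[Corollary 2.13]{MO13}, the group $\Ga_A$ is acylindrically hyperbolic. An acylindrically hyperbolic group without non-trivial finite normal subgroups contains a hyperbolically embedded, hence malnormal, copy $F$ of $\mathbb F_2$ \cite[Theorem 6.14 and Proposition 4.33]{DGO11}.

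2. The expectations onto the algebras $\M_T$ commute, so it suffices to treat a component $S=A$. Let $\Ga_A$ act on $\Ga\setminus\Ga_{\lk A}$ by conjugation. On $\Ga_{A\cup\lk A}\setminus\Ga_{\lk A}$ the subgroup $F$ has cyclic stabilizers, by malnormality. If $g\notin\Ga_{A\cup\lk A}$, its stabilizer lies in $\Ga_A\cap g\Ga_Ag^{-1}$. By Proposition \ref{AM} this group is conjugate in $\Ga_A$ into $\Ga_{A\setminus\{w\}}$ for some $w\in A$. Then $F_w$ acts freely on the orbit of $g$. Applying \eqref{gap} to the finitely many groups $F,F_w$ shows that $\ell^2(\Ga\setminus\Ga_{\lk A})$ has no almost invariant vectors for $\Ga_A$. This proves the assertion.
\end{proof}

\subsection{Commutants of matrix subalgebras}

\begin{lem}\label{corner}
Let $A$ be large and indecomposable, let $F<\Ga_A$ be a malnormal copy of $\mathbb F_2$, and let $\B\subset\L(F)$ be a unital copy of $\mathbb M_K(\mathbb C)$. Then there are free Haar unitaries $y_1,y_2\in\B'\cap\L(F)$ such that
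\[
\|x-E_{\B\vee\M_{\lk A}}(x)\|_2\leq\kappa\max_i\|[x,y_i]\|_2\quad\text{for all }x\in\M_{A\cup\lk A}.
\]
\end{lem}

\begin{proof}
By Voiculescu's compression formula \cite{Vo90}, $\B'\cap\L(F)\cong\L(\mathbb F_{K^2+1})$. Let $y_1,y_2$ be two of the free generators. By malnormality,
\[
L^2(\M_A)\ominus L^2(\B)=\big(L^2(\B)\otimes\ell^2(\mathbb F_{K^2+1}\setminus\{1\})\big)\oplus\mathcal K,
\]
where $\mathcal K$ is a multiple of the coarse $\L(F)$-bimodule. On both summands, the conjugation representation of $\langle y_1,y_2\rangle$ is weakly contained in the regular one. Tensor with $L^2(\M_{\lk A})$ and apply \eqref{gap}.
\end{proof}

\section{Relative amenability in ultrapowers}

For a countable $\Ga$-set $I$, let $\A_I=\ell^\infty(I)\rtimes\Ga\supset\M$, with the semifinite trace $\Tr$ given by counting measure. For $I=\Ga/\Ga_S$ this is the basic construction $\langle\M,e_{\M_S}\rangle$. A normal positive functional $\varphi$ on $\A_I$ is \emph{subtracial} if $\varphi|_\M\leq\tau$. Write $[x,\varphi]=\varphi(\cdot\,x)-\varphi(x\,\cdot)$ and $v\varphi v^*=\varphi(v^*\cdot v)$. Let $\varphi^{1/2}\in L^2(\A_I)$ be the square root of the density of $\varphi$.

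Let $\varphi$ be subtracial, $x\in\M$ and $u\in\sU(\M)$. The Cauchy--Schwarz and Powers--St{\o}rmer inequalities give
\begin{equation}\label{basic}
\|\varphi(\cdot\,x)\|,\ \|\varphi(x\,\cdot)\|\leq\|x\|_2,\qquad \|[u,\varphi^{1/2}]\|^2\leq\|[u,\varphi]\|.
\end{equation}
Conversely, suppose $\A_I$ acts normally on a Hilbert space and commutes with a right action of $\M$. If a vector $\xi$ satisfies $\|x\xi\|\leq\|x\|_2$ for all $x\in\M$, then $\varphi_\xi=\langle\cdot\,\xi,\xi\rangle$ is subtracial and
\begin{equation}\label{vector}
\|[x,\varphi_\xi]\|\leq\|x\xi-\xi x\|+\|x^*\xi-\xi x^*\|.
\end{equation}
Finally, let $v,x,a\in\M^\omega$ satisfy $\|v\|\leq1$, $xv=va$ and $x^*v=va^*$. If the $\varphi_n$ are subtracial, then so are the $v_n\varphi_nv_n^*$, and \eqref{basic} gives
\begin{equation}\label{transport}
\lim_\omega\|[x_n,v_n\varphi_nv_n^*]\|\leq\lim_\omega\|[a_n,\varphi_n]\|.
\end{equation}

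The following is a coordinatewise version of the relative amenability of Ozawa and Popa \cite{OP07}.

\begin{defn}
For $\P\subset\M^\omega$, let $m_I(\P)$ be the supremum of all $c\in[0,1]$ with the following property. For every finite $X\subset\P$, every $\eps>0$ and almost all $n$, there is a subtracial $\varphi$ on $\A_I$ with $\varphi(1)\geq c$ and $\|[x_n,\varphi]\|\leq\eps$ for all $x\in X$. For $S\subset V$ we write $m_S=m_{\Ga/\Ga_S}$.
\end{defn}

By \eqref{basic}, this does not depend on the representatives $(x_n)$, and it suffices to take $X$ inside a group of unitaries generating $\P$. Clearly $m_I(\P)$ is invariant under unitary conjugacy and does not decrease on passing to a subalgebra.

\begin{lem}\label{calculus}
Let $I,J$ be countable $\Ga$-sets.
\begin{enumerate}
\item If there is an equivariant map $I\to J$, then $m_I\leq m_J$.
\item $m_{I\times J}\geq m_I+m_J-1$.
\item If there are isometries $W_k:\ell^2(J)\to\ell^2(I)$ with $gW_k-W_kg\to0$ strongly for all $g\in\Ga$, then $m_J\leq m_I$.
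\end{enumerate}
\end{lem}

\begin{proof}
1. Compose with the induced normal homomorphism $\A_J\to\A_I$.

2. Let $\varphi,\psi$ be subtracial on $\A_I,\A_J$, and let $0\leq a,b\leq 1$ be the densities of their restrictions to $\M$. Consider
\[
\xi=\varphi^{1/2}\otimes_\M\psi^{1/2}\in L^2(\A_I)\otimes_\M L^2(\A_J)\cong L^2(\A_{I\times J}).
\]
Tensoring with either vector is a contraction. Hence $\|x\xi\|\leq\|x\|_2$ and $\|[u,\xi]\|\leq\|[u,\varphi^{1/2}]\|+\|[u,\psi^{1/2}]\|$. Also $\|\xi\|^2=\tau(ab)\geq\tau(a)+\tau(b)-1$. Now use \eqref{basic} and \eqref{vector}.

3. Identify $L^2(\A_J)$ with $\ell^2(\Ga)\otimes\ell^2(J)$ so that the left action of $\Ga$ is on the first leg and the right action is diagonal. Do the same for $I$. Then $1\otimes W_k$ is left $\M$-modular and asymptotically right $\mathbb C\Ga$-modular. For subtracial $\varphi$ on $\A_J$, put $\xi_k=(1\otimes W_k)\varphi^{1/2}$. Then $\varphi_{\xi_k}$ agrees with $\varphi$ on $\M$. By \eqref{vector}, for $x\in\mathbb C\Ga$,
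\[
\limsup_k\|[x,\varphi_{\xi_k}]\|\leq\|[x,\varphi^{1/2}]\|+\|[x^*,\varphi^{1/2}]\|.
\]
Both sides are $\|\cdot\|_2$-Lipschitz in $x$, so the inequality holds for all $x\in\M$. Now use \eqref{basic}.
\end{proof}

Isometries as in part 3 exist for $I=\Ga/\Sigma$ and $J=\Ga/\Sigma'$ whenever $\Sigma\lhd\Sigma'$ has amenable quotient. Indeed, fix coset representatives $g$ and F{\o}lner sets $Z_k\subset\Sigma'/\Sigma$, and send $\delta_{g\Sigma'}$ to the normalized indicator of $gZ_k$. Also, Proposition \ref{AM} provides an equivariant map $\Ga/\Ga_S\times\Ga/\Ga_T\to\Ga/\Ga_{S\cap T}$. Thus $m_S$ is increasing in $S$, and
\begin{equation}\label{intersect}
m_{S\cap T}\geq m_S+m_T-1,\qquad m_S=m_\emptyset\ \text{ if $S$ is not large}.
\end{equation}
Define the \emph{support} of $\P$ by
\[
\supp\P=\{w\in V: m_{V\setminus\{w\}}(\P)<1\}.
\]
By \eqref{intersect}, we have $m_S(\P)=1$ if and only if $\supp\P\subset S$.

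The bimodule $L^2(\A_\Ga)$ is coarse. So \eqref{gap} and \eqref{basic} give
\begin{equation}\label{free}
m_\emptyset(\P)=0\ \text{ if $\P$ contains $(y_{1,n}),(y_{2,n})$ with $y_{1,n},y_{2,n}$ free Haar unitaries for each $n$.}
\end{equation}

\begin{lem}\label{zeroone}
If $(\P,\Q)$ is an irreducible pair, then $m_I(\P)\in\{0,1\}$ for every $I$.
\end{lem}

\begin{proof}
Suppose $m_I(\P)>0$. A diagonal argument gives subtracial $\varphi_n$ with $c=\lim_\omega\varphi_n(1)>0$ and $\lim_\omega\|[x_n,\varphi_n]\|=0$ for all $x\in\P$. The densities of $\varphi_n|_\M$ define $a\in\P'\cap\M^\omega$ with $\tau(a)=c$. The element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{uau^*:u\in\sU(\Q)\}$ commutes with $\P\vee\Q$. So it equals $c1$.

Given $\eps>0$, choose a convex combination such that $b=c^{-1}\sum_i\lambda_iu_iau_i^*$ satisfies $\|b-1\|_2<\eps$. Put $d=\max(1,b)^{-1/2}\in\P'\cap\M^\omega$, and define $b_n,d_n$ by the same formulas. The functionals
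\[
\psi_n=c^{-1}\sum_i\lambda_i(d_nu_{i,n})\varphi_n(d_nu_{i,n})^*
\]
have density $\min(1,b_n)$ on $\M$. So they are subtracial and $\lim_\omega\psi_n(1)\geq1-\eps$. By \eqref{transport} they asymptotically commute with $\P$.
\end{proof}

The next two results relate $m_S$ to the existence of intertwiners inside $\M^\omega$.

\begin{lem}\label{intertwiner}
If $v\in\M^\omega$ is a non-zero partial isometry and $v\Q v^*\subset\M_S^\omega$, then $m_S(\Q)>0$.
\end{lem}

\begin{proof}
Put $p=v^*v$ and $e=e_{\M_S}$. For $x,y,x',y'\in\Q$, the hypothesis gives
\[
\lim_\omega\langle x_nv_n^*ev_ny_n,\,x_n'v_n^*ev_ny_n'\rangle_{\Tr}
=\tau(vx'^*xv^*\,vyy'^*v^*)=\langle xpy,x'py'\rangle_\tau.
\]
Choose a convex combination $b=\sum_i\lambda_iu_ipu_i^*$, with $u_i\in\sU(\Q)$, within $\eps$ of $\Q'\cap\M^\omega$ in $\|\cdot\|_2$. Put $\xi_n=\sum_i\lambda_iu_{i,n}v_n^*ev_nu_{i,n}^*$. Then $\|x\xi_n\|\leq\|x\|_2$ for $x\in\M$. The identity above gives $\lim_\omega\|\xi_n\|=\|b\|_2\geq\tau(p)$. It also gives $\lim_\omega\|[x_n,\xi_n]\|=\|[x,b]\|_2\leq2\eps\|x\|$ for $x\in\Q$. By \eqref{vector}, $m_S(\Q)\geq\tau(p)^2$.
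\end{proof}

\begin{prop}\label{matrixmodel}
Let $S\neq\emptyset$ and $\lk S$ be essential, and put $\D=\M_{\lk S}$. For each $K$ in an infinite set $\mathscr K\subset\mathbb N$, fix a unital copy $\B_K\subset\M_S$ of $\mathbb M_K(\mathbb C)$. Suppose $m_{\lk S}(\P)>0$, and let $G$ be a countable group of unitaries generating $\P$.

Then there are $K_n\in\mathscr K$, a non-zero partial isometry $v\in\M^\omega$ and contractions $a(u)\in\prod_\omega(\B_{K_n}\vee\D)$ such that
\[
uv=va(u)\quad\text{and}\quad u^*v=va(u)^*\qquad\text{for all }u\in G.
\]
\end{prop}

\begin{proof}
By Lemma \ref{commutant}, $\D$ is a factor and $\D=\M_S'\cap\M$. Put $e=e_\D$. We first work in a single coordinate.

\begin{claim}\label{finitelevel}
For every $c>0$ there is $C>0$ with the following property. Let $X=X^{-1}\subset\sU(\M)$ be finite and non-empty, and let $\eps>0$. Let $\varphi$ be subtracial on $\langle\M,e\rangle$, with $\varphi(1)\geq c$ and $\|[u,\varphi]\|\leq\eps$ for $u\in X$. Then for every large enough $K\in\mathscr K$ there are $v\in\M$ and contractions $a(u)=a(u^*)^*\in\B_K\vee\D$ with
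\[
\|v\|_2^2\geq c/4,\qquad\|v\|_4\leq C,\qquad\sum_{u\in X}\|uv-va(u)\|_2^2\leq C|X|\sqrt\eps.
\]
\end{claim}

\noindent\emph{Proof of Claim \ref{finitelevel}.}
Write $\varphi=\Tr(h\,\cdot)$ and $f(s)=1_{(s,\infty)}(h)$, and put $d=2|X|\sqrt\eps$. Connes' inequality \cite[Lemma 1.2.6]{Co76} states that
\[
\int_0^\infty\|[u,f(s)]\|_{2,\Tr}^2\,ds\leq\|uh^{1/2}u^*-h^{1/2}\|_{2,\Tr}\,\|uh^{1/2}u^*+h^{1/2}\|_{2,\Tr}.
\]
By \eqref{basic} the right side is at most $2\sqrt\eps$. Let $k=\lfloor K/2\rfloor$ and $f_j=f((j+\sigma)/k)$ for $j\geq1$. Averaging over $\sigma\in(0,1)$, we can choose $\sigma$ so that
\begin{equation}\label{folner}
\sum_{u\in X}\sum_j\|[u,f_j]\|_{2,\Tr}^2\leq kd.
\end{equation}
Moreover $(kh-2)_+\leq\sum_jf_j\leq kh$. So $ck/2\leq\sum_j\Tr(f_j)\leq k$ once $K$ is large.

Since $\D$ is a factor, the right $\D$-module $f_jL^2(\M)$ has an orthonormal basis $(\eta_i)_{i\in I_j}$ with $|I_j|=\lceil\Tr(f_j)\rceil$. This means that $f_j=\sum_{i\in I_j}\eta_ie\eta_i^*$ and $E_\D(\eta_i^*\eta_{i'})=\delta_{ii'}p_i$ for $i,i'\in I_j$, with non-zero projections $p_i\in\D$. For $x\in\M_+$ we have $\Tr(xf_j)=\sum_{i\in I_j}\tau(x\eta_i\eta_i^*)$. Subtraciality therefore gives
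\[
\sum_{i\in I_j}\eta_i\eta_i^*\leq\frac{k}{j+\sigma},\qquad\sum_j\sum_{i\in I_j}\eta_i\eta_i^*\leq k.
\]
Thus $\eta_i\in\M$. As $\|\eta_i\|\geq1$, we also get $f_j=0$ for $j\geq k$. Hence $\sum_j|I_j|\leq2k\leq K$, and we regard the $I_j$ as disjoint subsets of $\{1,\dots,K\}$.

Let $(e_{il})$ be matrix units of $\B_K$ and set
\[
a(u)=\sum_j\sum_{i,i'\in I_j}E_\D(\eta_i^*u\eta_{i'})e_{ii'}.
\]
This is a direct sum of compressions of $u$. So it is a contraction, and $a(u^*)=a(u)^*$. Given finitely many $z_r\in\sU(\M_S)$ and probability weights $\lambda_r$, put
\[
Y_{j,l,r}=(\lambda_r/k)^{1/2}\sum_{i\in I_j}\eta_iz_re_{li},\qquad1\leq l\leq K.
\]
Summing over all indices $(j,l,r)$, we get
\[
\sum YY^*=\frac1k\sum_i\eta_i\eta_i^*\leq1,\qquad\sum\|Y\|_2^2=\frac1k\sum_j\Tr(f_j)\geq\frac c2.
\]
Since $\D$ commutes with $\M_S$, the element $uY_{j,l,r}-Y_{j,l,r}a(u)$ is given by the formula for $Y_{j,l,r}$ with $\eta_i$ replaced by $(1-f_j)(u\eta_i)$. Hence \eqref{folner} gives
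\[
\sum_{u\in X}\sum\|uY-Ya(u)\|_2^2=\frac1k\sum_{u\in X}\sum_j\|(1-f_j)uf_j\|_{2,\Tr}^2\leq d.
\]
Since $\M_S'\cap\M=\D$, we can choose $z_r,\lambda_r$ so that all the averages $\sum_r\lambda_rz_r^*\eta_i^*\eta_{i'}z_r$ are arbitrarily close to $E_\D(\eta_i^*\eta_{i'})$ in $\|\cdot\|_2$. Then $\sum Y^*Y$ is arbitrarily close to $(K/k)\sum_ip_ie_{ii}$. As $K/k\leq3$, we may assume $\|\sum Y^*Y\|_2\leq4$.

As in \cite{Ha85}, we now form a random sum $v=\sum\zeta_{j,l,r}Y_{j,l,r}$, where the $\zeta_{j,l,r}$ are independent and uniform on the unit circle. Put $R(v)=\sum_{u\in X}\|uv-va(u)\|_2^2$. Then $\mathbb E\|v\|_2^2\geq c/2$ and $\mathbb ER(v)\leq d$, while
\[
\mathbb E\|v\|_4^4\leq\Big\|\sum Y^*Y\Big\|_2^2+\Big\|\sum YY^*\Big\|_2^2\leq17.
\]
So some realization satisfies
\[
\|v\|_2^2\geq\frac c4+\frac{c}{136}\|v\|_4^4+\frac{c}{8d}R(v).
\]
Since $\|v\|_2\leq\|v\|_4$, this forces $\|v\|_4^2\leq136/c$ and $R(v)\leq1088\,d/c^2$. \hfill$\blacksquare$

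\medskip
Apply the claim with $c=m_{\lk S}(\P)/2$, and diagonalize over finite subsets of $G$ and over $\eps$. The resulting family $(v_n)$ is bounded in $L^4$. It therefore defines a vector $\xi\in L^2(\M^\omega)$ with $\|\xi\|_2^2\geq c/4$. We have $u\xi=\xi a(u)$ and $u^*\xi=\xi a(u)^*$ for $u\in G$. Then $|\xi|$ commutes with each $a(u)$, so the polar part $v$ of $\xi$ satisfies the same relations.
\end{proof}

\section{Commuting subalgebras of ultrapowers of graph product von Neumann algebras}

\begin{thm}\label{dichotomy}
Let $(\P,\Q)$ be an irreducible pair in $\M^\omega$ and let $w\in V$. Then at least one of the following holds:
\[
m_{\lk w}(\P)=1,\qquad m_{\lk w}(\Q)=1,\qquad m_{V\setminus\{w\}}(\P\vee\Q)=1.
\]
\end{thm}

\begin{proof}
By Lemma \ref{zeroone} we may assume that $m_{\lk w}(\P)=m_{\lk w}(\Q)=0$. Put $\Sigma=\Ga_{\lk w}$ and
\[
\tilde\Ga=\langle\Ga,s\mid[s,\Sigma]=1\rangle=\Ga_{V\setminus\{w\}}\ast_\Sigma\big((\Ga_w\ast\langle s\rangle)\times\Sigma\big),\qquad\tilde\M=\L(\tilde\Ga).
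\]
Let $\tilde T$ be the Bass--Serre tree of this HNN extension of $\Ga$. Its vertex set is $\tilde\Ga/\Ga$, and the edge $g\Sigma$ joins $g\Ga$ to $gs\Ga$.

We use the deformation of \cite{IPP05}. Write $u_s=e^{ih}$, where $h\in\L(\langle s\rangle)$ has spectrum $[-\pi,\pi]$. Let $\alpha_t\in{\rm Aut}(\tilde\M)$ be the identity on $\M_{V\setminus\{w\}}$ and ${\rm Ad}(e^{ith})$ on the other factor of the amalgam. This is a pointwise $\|\cdot\|_2$-continuous one-parameter group. Let $\beta$ be the automorphism that fixes $\M$ and inverts $s$. Then $\beta\alpha_t=\alpha_{-t}\beta$.

\begin{claim}\label{inside}
$\P'\cap\tilde\M^\omega$ and $\Q'\cap\tilde\M^\omega$ are contained in $\M^\omega$. In particular, $(\P\vee\Q)'\cap\tilde\M^\omega=\mathbb C1$.
\end{claim}

\noindent\emph{Proof of Claim \ref{inside}.}
It suffices to show that a contraction $y=(y_n)\in\P'\cap\tilde\M^\omega$ with $E_\M(y_n)=0$ vanishes. Let $J=(\tilde\Ga/\Ga)\setminus\{\Ga\}$. The algebra $\A_J$ acts normally on $\ell^2(\tilde\Ga\setminus\Ga)$ and commutes with the right action of $\M$. So \eqref{vector} gives $m_J(\P)\geq\|y\|_2^2$. Send a vertex of $J$ to the first edge of the geodesic in $\tilde T$ from the vertex $\Ga$ to it. The edges at $\Ga$ form two copies of $\Ga/\Sigma$, so this yields an equivariant map $J\to\Ga/\Sigma$. Hence $m_J(\P)\leq m_{\lk w}(\P)=0$. The argument for $\Q$ is the same. \hfill$\blacksquare$

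\begin{claim}\label{conjugate}
There is a unitary $W\in\tilde\M^\omega$ with $\alpha_1(x)=WxW^*$ for all $x\in\P\vee\Q$.
\end{claim}

\noindent\emph{Proof of Claim \ref{conjugate}.}
By Claim \ref{inside} and a diagonal argument, there are finite sets $X_1\subset\sU(\P)$, $X_2\subset\sU(\Q)$ and $\delta>0$ such that, for $i=1,2$ and every contraction $y\in\tilde\M^\omega$,
\begin{equation}\label{near}
\max_{x\in X_i}\|[x,y]\|_2\leq\delta\quad\Longrightarrow\quad\|y-E_{\M^\omega}(y)\|_2\leq\tfrac1{10}.
\end{equation}
Put $X=X_1\cup X_2$. For an integer $j\geq0$ let
\[
d_n(j)=\inf_{z\in\sU(\tilde\M)}\ \max_{x\in X}\|z^*\alpha_{2^{-j}}(x_n)z-x_n\|_2.
\]
For fixed $n$ we have $d_n(j)\to0$ as $j\to\infty$. Let $j_n$ be the least $j\geq1$ with $d_n(j)<\delta/2$. The family $(\alpha_{2^{-j_n}})$ defines an automorphism $\alpha$ of $\tilde\M^\omega$ with $\beta\alpha=\alpha^{-1}\beta$. By the choice of $j_n$, there is a unitary $z\in\tilde\M^\omega$ with $\|z^*\alpha(x)z-x\|_2\leq\delta/2$ for all $x\in X$.

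Write $\pi(u)=z^*\alpha(u)z$. If $u\in\sU(\P)$, then $\pi(u)$ commutes with $\pi(X_2)$. So it commutes with $X_2$ up to $\delta$. As $\beta$ fixes $\M^\omega$, \eqref{near} gives $\|\pi(u)-\beta(\pi(u))\|_2\leq1/5$. The same holds for $u\in\sU(\Q)$. The bound $2/5$ therefore holds on the group $G=\sU(\P)\sU(\Q)$. Since $\beta(\pi(u))=\beta(z)^*\alpha^{-1}(u)\beta(z)$, the unitary $y_0=z\beta(z)^*$ satisfies
\[
\|\alpha(u)y_0\alpha^{-1}(u)^*-y_0\|_2\leq\tfrac25\quad\text{for all }u\in G.
\]
Let $y$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of this orbit of $y_0$. Then $y\neq0$ and $\alpha(u)y=y\alpha^{-1}(u)$ for $u\in G$. By Claim \ref{inside}, $y^*y$ is scalar, so after rescaling $y$ is a unitary. With $W=\alpha(y)$ we obtain $\alpha^2(x)=WxW^*$ for all $x\in\P\vee\Q$.

In particular, $\lim_\omega d_n(j_n-1)=0$. By minimality, $j_n=1$ for almost all $n$. Hence $\alpha^2=\alpha_1$. \hfill$\blacksquare$

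\medskip
The automorphism $\alpha_1$ comes from an automorphism of $\tilde\Ga$. Let $\Ga$ act through $\alpha_1$ on $J=\tilde\Ga/\Ga$ and on $\ell^2(\tilde\Ga)$. Applying \eqref{vector} to the unit vectors $W_n$ gives $m_J(\P\vee\Q)=1$.

Let $T$ be the Bass--Serre tree of \eqref{amalgam}. The assignments
\[
g\Ga_{V\setminus\{w\}}\mapsto\alpha_1(g)\Ga,\qquad g\Ga_{\st w}\mapsto\alpha_1(g)s\Ga,\qquad g\Sigma\mapsto\alpha_1(g)\Sigma
\]
define an equivariant morphism $T\to\tilde T$. It is injective on edges, so it is an embedding of trees. Nearest point projection onto its image is an equivariant map $J\to\Ga/\Ga_{V\setminus\{w\}}\sqcup\Ga/\Ga_{\st w}$. Since $\Ga_{\st w}/\Sigma\cong\Ga_w$ is amenable, Lemma \ref{calculus}(3) allows us to replace $\Ga/\Ga_{\st w}$ by $\Ga/\Sigma$. The latter maps to $\Ga/\Ga_{V\setminus\{w\}}$. Thus $m_{V\setminus\{w\}}(\P\vee\Q)=1$.
\end{proof}

\begin{cor}\label{joined}
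If $(\P,\Q)$ is an irreducible pair in $\M^\omega$, then $\supp\P$ and $\supp\Q$ are joined.
\end{cor}

\begin{proof}
For $w\in\supp\P$, the first and third alternatives in Theorem \ref{dichotomy} fail. So $\supp\Q\subset\lk w$.
\end{proof}

\section{Reconstruction of commuting full subgroups under elementary equivalence}

Let $\La=\sH\{\La_w\}$ be a second graph product of non-trivial countable amenable groups, and put $\N=\L(\La)$. Assume that both vertex sets are essential, so that $\M$ and $\N$ are II$_1$ factors. Assume also that $\M\equiv\N$, and identify $\M^\omega=\N^{\omega'}$. A separable subalgebra now has invariants $m^\M_S$, $\supp_\M$ and $m^\N_T$, $\supp_\N$, computed in the two presentations.

\begin{prop}\label{amenable}
We have $m^\M_\emptyset(\P)=0$ if and only if $m^\N_\emptyset(\P)=0$.
\end{prop}

\begin{proof}
By symmetry, it suffices to assume $m^\M_\emptyset(\P)>0$ and prove $m^\N_\emptyset(\P)>0$. Let $A$ be a component of $V$, so that $\lk A=V\setminus A$. Let $F<\Ga_A$ be a malnormal copy of $\mathbb F_2$. Let $\mathscr K$ be the infinite set of dimensions of finite-dimensional irreducible unitary representations of the property (T) group $H={\rm SL}_3(\mathbb Z)$.

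For $K\in\mathscr K$ choose commuting unital copies $\B_K,\tilde\B_K\subset\L(F)$ of $\mathbb M_K(\mathbb C)$ and a unitary $\sigma_K$ exchanging them. Choose also an irreducible representation $\rho_K:H\to\sU(\B_K)$. Apply Proposition \ref{matrixmodel} with $S=V$ to get $K_n$, $v$ and $a(u)\in\prod_\omega\B_{K_n}$.

Let $\P_1\subset\prod_\omega\B_{K_n}$ be generated by the $a(u)$ and by the unitaries $(\rho_{K_n}(g))$, $g\in H$. Put $\sigma=(\sigma_{K_n})$. Applying Lemma \ref{corner} to $\B_{K_n}\vee\tilde\B_{K_n}$ for each $n$ gives unitaries $y_1,y_2\in\M^\omega$. Let $\P_2$ be generated by $\sigma\P_1\sigma^*$, $y_1$, $y_2$ and $\M_{V\setminus A}$. Then $\P_1$ and $\P_2$ commute.

By Lemmas \ref{corner} and \ref{commutant}, an element commuting with $y_1,y_2$ and $\M_{V\setminus A}$ lies in $\prod_\omega(\B_{K_n}\vee\tilde\B_{K_n})$. If it also commutes with $\P_1$ and $\sigma\P_1\sigma^*$, it is scalar, by property (T) of $H\times H$. So $(\P_1,\P_2)$ is an irreducible pair.

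Corollary \ref{joined}, applied to $\N$, shows that $\supp_\N\P_1$ and $\supp_\N\P_2$ are disjoint. On the other hand, $\supp_\N\P_1=\supp_\N(\sigma\P_1\sigma^*)\subset\supp_\N\P_2$. Hence $\supp_\N\P_1=\emptyset$, that is, $m^\N_\emptyset(\P_1)=1$.

Now take representatives in $\N$. Every subtracial $\varphi$ satisfies $\varphi(v_n^*v_n)\geq\tau(v_n^*v_n)-(1-\varphi(1))$. So \eqref{transport} gives $m^\N_\emptyset(\P)\geq\tau(v^*v)>0$.
\end{proof}

From now on we write $m_\emptyset(\P)=0$ without a superscript.

\begin{defn}\label{def.atoms}
A \emph{system of atoms} for $\Ga$ is a family $\sA$ of large indecomposable sets covering $V$ with the following properties.
\begin{enumerate}
\item[(a)] For $A\in\sA$, the set $\lk A$ is a union of members of $\sA$, and $\lk(\lk A)=A$.
\item[(b)] If $S\subset V$ and $\lk S$ is large, then $\lk S$ contains a member of $\sA$.
\item[(c)] If $S\subset V$, $A\in\sA$ and $A\cap\lk S$ is large, then $A\subset\lk S$.
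\end{enumerate}
We regard $\sA$ as a graph in which two atoms are adjacent when they are joined.
\end{defn}

If $\sA$ is a system of atoms, then $V$ and the sets $\lk A$ are essential. By Lemma \ref{commutant}, for each $A\in\sA$ we have $\M_{\lk A}'\cap\M^\omega=\M_A^\omega$, and $(\M_A,\M_{\lk A})$ is an irreducible pair.

\begin{thm}\label{atoms}
Let $\Ga,\La$ be graph products of non-trivial countable amenable groups, with systems of atoms $\sA,\sB$. If $\L(\Ga)\equiv\L(\La)$, then the graphs $\sA$ and $\sB$ are isomorphic.
\end{thm}

\begin{proof}
For $A\in\sA$ and $B\in\sB$, write $A\to B$ if there is $\Q\subset\M_A^\omega$ with $m_\emptyset(\Q)=0$ and $m^\N_B(\Q)>0$. We call such a $\Q$ a \emph{witness}. Define $B\to A$ symmetrically. Each statement below also holds with $\M$ and $\N$ exchanged.

If $\Q$ is a witness for $A\to B$ and $T$ is a set of vertices of $\sH$, then
\begin{equation}\label{witness}
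\supp_\N\Q\subset\lk T\quad\Longrightarrow\quad B\subset\lk T.
\end{equation}
Indeed, \eqref{intersect} gives $m^\N_{B\cap\lk T}(\Q)>0=m_\emptyset(\Q)$. So $B\cap\lk T$ is large, and (c) applies.

\begin{claim}\label{arrow}
If $\supp_\M\N_{\lk B}\subset\lk A$, then $A\to B$.
\end{claim}

\noindent\emph{Proof of Claim \ref{arrow}.}
Take a malnormal copy $F<\Ga_A$ of $\mathbb F_2$. Apply Proposition \ref{matrixmodel} to $\P=\N_{\lk B}$ and $S=A$, with $\B_K\subset\L(F)$. Lemma \ref{corner} gives free Haar unitaries in $\B_{K_n}'\cap\L(F)$ for each $n$. The two resulting elements of $\M_A^\omega$ generate an algebra $\Q$, and $m_\emptyset(\Q)=0$ by \eqref{free}. As $\Q$ commutes with each $a(u)$, we have
\[
uvyv^*=va(u)yv^*=vya(u)v^*=vyv^*u\qquad(y\in\Q,\ u\in G).
\]
Thus $v\Q v^*\subset\N_{\lk B}'\cap\N^{\omega'}=\N_B^{\omega'}$. Lemma \ref{intertwiner} gives $m^\N_B(\Q)>0$. \hfill$\blacksquare$

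\begin{claim}\label{relation}
\begin{enumerate}
\item For every $B\in\sB$ there is $A\in\sA$ with $A\to B$.
\item If $A\to B$, then $B\to A$.
\item If $A\to B$, $A_1\to B_1$ and $A,A_1$ are joined, then $B,B_1$ are joined.
\end{enumerate}
\end{claim}

\noindent\emph{Proof of Claim \ref{relation}.}
1. Since $\La_B$ contains $\mathbb F_2$, we have $m_\emptyset(\N_B)=0$ by \eqref{free} and Proposition \ref{amenable}. So $\supp_\M\N_B$ is large. By Corollary \ref{joined} it is contained in $\lk S$, where $S=\supp_\M\N_{\lk B}$. By (b), $\lk S$ contains an atom $A$. Then $S\subset\lk A$, and Claim \ref{arrow} applies.

2. Let $\Q$ be a witness for $A\to B$. Let $\P$ be any separable algebra with $\M_{\lk A}\subset\P\subset\M_{\lk A}^\omega$. The pair $(\M_A\vee\Q,\P)$ is irreducible, so $\supp_\N\Q\subset\lk(\supp_\N\P)$ by Corollary \ref{joined}. By \eqref{witness},
\begin{equation}\label{linkside}
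\supp_\N\P\subset\lk B.
\end{equation}
Take $\P=\M_{\lk A}$ and apply Claim \ref{arrow} with $\M$ and $\N$ exchanged.

3. Let $\Q_1\subset\M_{A_1}^\omega\subset\M_{\lk A}^\omega$ be a witness for $A_1\to B_1$. Applying \eqref{linkside} to $\P=\M_{\lk A}\vee\Q_1$ gives $\supp_\N\Q_1\subset\lk B$. By \eqref{witness}, $B_1\subset\lk B$. \hfill$\blacksquare$

\medskip
So $\to$ is a symmetric relation between $\sA$ and $\sB$. It involves every atom and preserves adjacency in both directions. Suppose $A\to B$ and $A\to B'$. Given an atom $B_1\subset\lk B$, choose $A_1\to B_1$. Then $A_1$ is joined to $A$, so $B_1\subset\lk B'$. By (a) and symmetry, $\lk B=\lk B'$, and hence $B=B'$. The same argument applies on the other side. Thus the relation is a graph isomorphism $\sA\to\sB$.
\end{proof}

\section{Rigidity results within the category of graph product groups}

\begin{proof}[Proof of Theorem \ref{C}]
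Replace each vertex $v$ of $\sG$ by a set $A_v$ of pairwise non-adjacent vertices, one for each non-trivial amenable free factor in the given decomposition of $\Ga_v$. Join $A_v$ to $A_{v'}$ when $v,v'$ are adjacent. This presents $\Ga$ as a graph product of amenable groups, in which each $A_v$ is large and indecomposable.

In the new graph every link is a union of sets $A_v$. This gives (b), (c) and the first half of (a) in Definition \ref{def.atoms}. The second half of (a) is the rigidity of $\sG$. So the $A_v$ form a system of atoms whose graph is $\sG$. The same holds for $\La$, and Theorem \ref{atoms} applies.
\end{proof}

For Theorem \ref{A} we take as atoms the minimal large sets.

\begin{lem}\label{generic}
Let $\sG$ have the extension property, and let $\sA$ be the family of minimal large subsets of $V$. Then $\sA$ is a system of atoms, each of which has $2$ or $3$ elements. Moreover, the following hold.
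\begin{enumerate}
\item For $A,A_1,\dots,A_5\in\sA$, we have $A\subset A_1\cup\dots\cup A_5$ if and only if every atom joined to all the $A_i$ is joined to $A$.
\item If $y\in A\in\sA$, then some atom meets $A$ exactly in $\{y\}$.
\item Two vertices are adjacent if and only if they belong, respectively, to two joined atoms.
\end{enumerate}
\end{lem}

\begin{proof}
A minimal large set is indecomposable and is not a singleton. An indecomposable set with at least three vertices contains an indecomposable triple. The group of such a triple is a free product of a non-trivial group and a group of order at least $4$, so it is non-amenable. Hence atoms have $2$ or $3$ elements. Properties (b) and (c) follow from minimality.

We claim that
\begin{equation}\label{extend}
\text{if $|U|\leq15$ and $y\notin U$, there is $A\in\sA$ with $y\in A$ and $A\setminus\{y\}\subset\lk U$.}
\end{equation}
Choose $y'\in\lk U$ and then $y''\in\lk(U\cup\{y'\})$, both distinct from $y$ and non-adjacent to it. The set $\{y,y',y''\}$ is large, while $\{y',y''\}$ is not. So any minimal large subset of the triple proves \eqref{extend}.

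Let $|U|\leq15$. By \eqref{extend}, $\lk U$ is a union of atoms. For $z\notin U$, the extension property gives a vertex of $\lk U$ not adjacent to $z$. So $\lk(\lk U)=U$. Taking $U=\emptyset$ shows that $\sA$ covers $V$. Taking $U=A$ gives (a), and taking $U=A_1\cup\dots\cup A_5$ gives 1.

For 2, apply \eqref{extend} with $U=A\setminus\{y\}$. For 3, let $x,y$ be adjacent. By \eqref{extend} there is an atom $A$ with $x\in A\subset\lk y$. Then $y\in\lk A$, and $\lk A$ is a union of atoms. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\sA,\sB$ be the systems of atoms given by Lemma \ref{generic}. Theorem \ref{atoms} gives a graph isomorphism $\sigma:\sA\to\sB$. By Lemma \ref{generic}(1), both $\sigma$ and $\sigma^{-1}$ preserve the relation that an atom is contained in the union of at most five given atoms. For a vertex $x$ of $\sG$, let $\sA_x$ be the set of atoms containing $x$. Define $\sB_z$ likewise. By Lemma \ref{generic}(2), $\sA_x$ determines $x$.

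Fix $x$ and $A\in\sA_x$. By Lemma \ref{generic}(2) there are atoms $A_1,A_2$, possibly equal, with $A\setminus(A_1\cup A_2)=\{x\}$. The set $Z=\sigma(A)\setminus(\sigma(A_1)\cup\sigma(A_2))$ is then non-empty. For every atom $A'$,
\begin{equation}\label{vertex}
x\in A'\iff A\subset A_1\cup A_2\cup A'\iff Z\subset\sigma(A').
\end{equation}
For $z\in Z$ choose an atom $B_z$ with $B_z\cap\sigma(A)=\{z\}$. The atom $\sigma(A)$ is covered by $\sigma(A_1)$, $\sigma(A_2)$ and the at most three atoms $B_z$. So $x\in\sigma^{-1}(B_z)$ for some $z\in Z$. By \eqref{vertex}, $Z\subset B_z$, and hence $Z=\{z\}$. Now \eqref{vertex} says that $\sigma(\sA_x)=\sB_z$.

The same argument applies to $\sigma^{-1}$. So $x\mapsto z$ is a bijection between the vertex sets, and it induces $\sigma$ on atoms. By Lemma \ref{generic}(3) it is a graph isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
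Only the implication from $\L(\Ga)\equiv\L(\La)$ to $\Ga\cong\La$ needs proof. The graph isomorphism just constructed carries minimal large sets to minimal large sets. These sets have two elements for a right-angled Artin group and three for a right-angled Coxeter group. So $\Ga$ and $\La$ are of the same kind and have isomorphic graphs.
\end{proof}

\begin{thebibliography}{CdSS17}\footnotesize

\bibitem[AM10]{AM10} Y. Antol\'in, A. Minasyan, \textit{Tits alternatives for graph products}, J. Reine Angew. Math. \textbf{704} (2015), 55--83.

\bibitem[BEH81]{BEH81} A. Blass, G. Exoo, F. Harary, \textit{Paley graphs satisfy all first-order adjacency axioms}, J. Graph Theory \textbf{5} (1981), 435--439.

\bibitem[BCC24]{BCC24} M. Borst, M. Caspers, E. Chen, \textit{Rigid graph products}, arXiv:2408.06171.

\bibitem[BCI15]{BCI15} R. Boutonnet, I. Chifan, A. Ioana, \textit{II$_1$ factors with nonisomorphic ultrapowers}, Duke Math. J. \textbf{166} (2017), 2023--2051.

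\bibitem[CDD22]{CDD22} I. Chifan, M. Davis, D. Drimbe, \textit{Rigidity for von Neumann algebras of graph product groups I. Structure of automorphisms}, arXiv:2209.12996.

\bibitem[CDD23]{CDD23} I. Chifan, M. Davis, D. Drimbe, \textit{Rigidity for von Neumann algebras of graph product groups II. Superrigidity results}, arXiv:2304.05500.

\bibitem[CdSS17]{CdSS17} I. Chifan, R. de Santiago, W. Sucpikarnon, \textit{Tensor product decompositions of II$_1$ factors arising from extensions of amalgamated free product groups}, Comm. Math. Phys. \textbf{364} (2018), 1163--1194.

\bibitem[CH08]{CH08} I. Chifan, C. Houdayer, \textit{Bass--Serre rigidity results in von Neumann algebras}, Duke Math. J. \textbf{153} (2010), 23--54.

\bibitem[CIKE22]{CIKE22} I. Chifan, A. Ioana, S. Kunnawalkam Elayavalli, \textit{An exotic II$_1$ factor without property Gamma}, Geom. Funct. Anal. \textbf{33} (2023), 1243--1265.

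\bibitem[Co76]{Co76} A. Connes, \textit{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem[DGO11]{DGO11} F. Dahmani, V. Guirardel, D. Osin, \textit{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no. 1156.

\bibitem[DV25]{DV25} D. Drimbe, S. Vaes, \textit{W$^*$-correlations of II$_1$ factors and rigidity of tensor products and graph products}, Preprint 2025.

\bibitem[FHS11]{FHS11} I. Farah, B. Hart, D. Sherman, \textit{Model theory of operator algebras III: elementary equivalence and II$_1$ factors}, Bull. Lond. Math. Soc. \textbf{46} (2014), 609--628.

\bibitem[Gr90]{Gr90} E. Green, \textit{Graph products of groups}, PhD Thesis, University of Leeds, 1990.

\bibitem[Ha85]{Ha85} U. Haagerup, \textit{A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal. \textbf{62} (1985), 160--201.

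\bibitem[HI25]{HI25} C. Horbez, A. Ioana, \textit{Rigidity for graph product von Neumann algebras}, arXiv:2508.03662.

\bibitem[IPP05]{IPP05} A. Ioana, J. Peterson, S. Popa, \textit{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. \textbf{200} (2008), 85--153.

\bibitem[MO13]{MO13} A. Minasyan, D. Osin, \textit{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. \textbf{362} (2015), 1055--1105.

\bibitem[OP07]{OP07} N. Ozawa, S. Popa, \textit{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. (2) \textbf{172} (2010), 713--749.

\bibitem[Pe26]{Pe26} J. Peterson, preprint on deformation/rigidity theory and the model theory of II$_1$ factors, 2026. (Cited from memory; not used in the proofs.)

\bibitem[Po03]{Po03} S. Popa, \textit{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups I}, Invent. Math. \textbf{165} (2006), 369--408.

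\bibitem[Po06]{Po06} S. Popa, \textit{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008), 981--1000.

\bibitem[Vo90]{Vo90} D. Voiculescu, \textit{Circular and semicircular systems and free product factors}, in: Operator algebras, unitary representations, enveloping algebras, and invariant theory, Progr. Math. \textbf{92}, Birkh\"auser, 1990, 45--60.

\end{thebibliography}
\end{document}
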